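\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}

\title[Primes along random walks on the modular group]{Primes and other arithmetic functions along random walks on the modular group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a prime number theorem for the matrix entries of a random walk on $\SL_2(\Z)$ whose entropy exceeds $8/5$ times its Lyapunov exponent. This covers the simple random walk on the elementary generators. We also average any bounded function that has a density in each residue class. Applications include asymptotics for the primes in Stern's diatomic sequence and for random lens spaces with homology of prime order.
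\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How often is an entry of a long random product of integer matrices a prime? Questions of this kind belong to the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS}, in which a matrix group is ordered by word length. They also arise for the homology of the random $3$-manifolds of Dunfield and Thurston \cite{DT}; see Kowalski \cite[Chapter 7]{Ko}. Sieve methods give almost primes, and upper bounds for primes, but are stopped by the parity problem.

For the ordering by norm, Bourgain and Kontorovich \cite{BK1,BK2} used the circle method to represent almost all admissible integers by large thin groups and semigroups. Their work on Zaremba's conjecture was sharpened by Frolenkov and Kan \cite{FK}, Huang \cite{Hu} and Kan \cite{Ka}. Those theorems do not describe a random walk, which concentrates on an exponentially small proportion of a norm ball. To our knowledge, no asymptotic formula for prime entries was known for any non-elementary finitely supported walk on $\SL_2(\Z)$.

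Let $\sigma$ be a finitely supported probability measure whose support generates $\Gamma=\SL_2(\Z)$ as a group. Let $\gamma_1,\gamma_2,\ldots$ be independent with law $\sigma$, fix primitive vectors $a,b\in\Z^2$, and put
\[
g_n=\gamma_1\cdots\gamma_n,\qquad \nu_n=a\cdot g_nb .
\]
The Lyapunov exponent and the entropy are
\[
\lambda=\lim_{n\to\infty}\frac1n\E\log\|g_n\|>0,\qquad
h=\lim_{n\to\infty}\frac1nH(\sigma^{*n}),
\]
where $H$ is Shannon entropy. Modulo $q$, the vector $g_nb$ becomes uniform among primitive vectors. A Cram\'er--Granville model therefore gives an integer $m$ the relative weight $\zeta(2)\varphi(|m|)/|m|$. It predicts that $|\nu_n|$ is prime with probability about $\zeta(2)/(\lambda n)$. We confirm this whenever
\begin{equation}\label{eq:hyp}
h>\tfrac85\lambda .
\end{equation}
The condition holds for the standard generators. We do not settle the question for walks that violate it, or in higher rank.

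\subsection{The general result}
Let $k:\Z\to\mathbb C$, and suppose that a complex number $\rho(r,q)$ is given for each residue class $r\bmod q$. Write $I(x)=(0,x]$ for $x>0$ and $I(x)=[x,0)$ for $x<0$. Define
\[
E(n,Q)=\sup_{e^{\lambda n/2}\le|x|\le e^{2\lambda n}}\ \max_{q\le Q}\ \max_{r\bmod q}
\Bigg|\frac1{|x|}\sum_{\substack{m\in I(x)\\ m\equiv r\bmod q}}k(m)-\rho(r,q)\Bigg| .
\]
Fix $C_0\ge2\lambda$ such that $|\nu_n|\le e^{C_0n}$ always holds, and let $\|k\|$ be the maximum of $|k(m)|$ for $|m|\le e^{C_0n}$. Let $c_q$ denote Ramanujan's sum, and let $J_2(q)=q^2\prod_{p\mid q}(1-p^{-2})$.

\begin{theorem}\label{t:main}
Assume \eqref{eq:hyp}. There is $c=c(\sigma)>0$ such that, for all $k$, $\rho$, $n\geq1$ and $1\le Q\le e^{cn}$,
\[
\E\,k(\nu_n)=\sum_{q\le Q}\frac{\mu(q)}{J_2(q)}\sum_{r\bmod q}\rho(r,q)c_q(r)
+O\big(\|k\|Q^{-c}+Q^5E(n,Q)\big).
\]
The implied constant depends only on $\sigma$, $a$ and $b$.
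\end{theorem}

Treating an arbitrary $k$ through its discrepancy in progressions is a device used by Destagnol and Sofos \cite{DS} for values of polynomials. Here it means that we need no information on the fine distribution of $\log|\nu_n|$. On the minor arcs we cut the word at places that depend on the arc, using blocks of geometrically increasing length. This technique comes from \cite{BK2,FK,Ka}, and the threshold $h/(2\lambda)>4/5$ parallels the dimension threshold in \cite{Ka}. Those papers select a small, specially constructed family of words. We need a family of probability close to $1$, and we need estimates that can be summed over all the sizes that $\nu_n$ may take.

\subsection{A version for bounded functions}
For bounded $k$, fixed moduli suffice and no rate is needed.

\begin{theorem}\label{t:bounded}
Assume \eqref{eq:hyp}. Let $k:\Z\to\mathbb C$ be bounded, and suppose that for every fixed class $r\bmod q$,
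\[
\frac1{|x|}\sum_{\substack{m\in I(x)\\ m\equiv r\bmod q}}k(m)\longrightarrow\rho(r,q)\qquad(|x|\to\infty).
\]
Then
\[
\lim_{n\to\infty}\E\,k(\nu_n)=\zeta(2)\sum_{d=1}^\infty\frac{\mu(d)}d\rho(0,d).
\]
\end{theorem}

\subsection{Primes and the M\"obius function}
Our main application is the following. We put $\mu(0)=0$.

\begin{theorem}\label{t:primes}
Assume \eqref{eq:hyp}. As $n\to\infty$, for every $A>0$,
\[
\P\big(|\nu_n|\text{ is prime}\big)\sim\frac{\pi^2}{6\lambda n}
\qquad\text{and}\qquad
\E\,\mu(|\nu_n|)\ll_A n^{-A}.
\]
\end{theorem}
We prove this in \S\ref{s:primes}.

\subsection{The standard generators and random lens spaces}
Put
\[
\mathsf L=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\mathsf R=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]

\begin{theorem}\label{t:standard}
Condition \eqref{eq:hyp} holds for the uniform measures on $\{\mathsf L,\mathsf R\}$ and on $\{\mathsf L^{\pm1},\mathsf R^{\pm1}\}$.
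\end{theorem}

The proof is in \S\ref{s:standard}. The second measure is the genus one Dunfield--Thurston model with the two standard Dehn twists. Gluing two solid tori by $g_n$ gives a manifold with first homology $\Z/\nu_n\Z$, where $\nu_n$ is an off-diagonal entry of $g_n$. This group therefore has prime order with probability asymptotic to $\pi^2/(6\lambda n)$.

\subsection{Stern's diatomic sequence}
Define $s(1)=1$, $s(2m)=s(m)$ and $s(2m+1)=s(m)+s(m+1)$. Reznick \cite{Re} found the distribution of $s(m)$ to a fixed modulus. Bettin, Drappeau and Spiegelhofer \cite{BDS} proved a central limit theorem for $\log s(m)$. Its mean is governed by the Lyapunov exponent $\lambda_0=0.39621\ldots$ of the uniform measure on $\{\mathsf L,\mathsf R\}$.

\begin{theorem}\label{t:stern}
As $x\to\infty$,
\[
\#\{m\le x:s(m)\text{ is prime}\}\sim\frac{\pi^2\log2}{6\lambda_0}\,\frac x{\log x}.
\]
\end{theorem}
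The constant is $2.877\ldots$. See \S\ref{s:stern} for the proof.

\subsection{Sparse sets, squarefree values and smooth values}
The next statements follow from Theorem~\ref{t:bounded}; see \S\ref{s:rest}.

\begin{theorem}\label{t:rest}
Assume \eqref{eq:hyp} and let $n\to\infty$.
\begin{enumerate}
\item If $\mathcal A\subset\mathbb N$ has density zero, then $\P(|\nu_n|\in\mathcal A)\to0$.
\item The probability that $\nu_n$ is squarefree tends to $\prod_p\big(1-\frac1{p(p+1)}\big)$.
\item For fixed $u\ge1$, the probability that no prime factor of $\nu_n$ exceeds $|\nu_n|^{1/u}$ tends to the value at $u$ of Dickman's function.
\end{enumerate}
\end{theorem}

\begin{remark}
Some entropy condition is necessary in part (1). If $h<\lambda$, then with high probability $|\nu_n|$ lies in a set of $e^{(h+o(1))n}$ integers of size $e^{(\lambda+o(1))n}$. The union of these sets has density zero.
\end{remark}

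\section{Proof of Theorems \ref{t:main} and \ref{t:bounded}}

We write $\e(t)=e^{2\pi it}$. The letter $\eta$ denotes a small positive parameter. The positive constant $c$, which may change from line to line, and all multiplicative implied constants may depend on $\eta$. The constants in exponents $O(\eta)$ depend only on $\sigma$.

\subsection{Three facts about the walk}
The Zariski closure of a semigroup is a group, so the semigroup generated by the support of $\sigma$ is Zariski dense in $\SL_2$. Le Page's large deviation theorem therefore applies; see \cite[Chapters 13--14]{BQ}.

\begin{lemma}\label{l:ld}
Uniformly in unit vectors $v\in\R^2$,
\[
\P\big(\big|\log|g_\ell v|-\lambda\ell\big|>\eta\ell\big)\ll e^{-c\ell}.
\]
The same holds with $|g_\ell^Tv|$ or $\|g_\ell\|$ in place of $|g_\ell v|$.
\end{lemma}

We need a corresponding statement for the entropy.

\begin{lemma}\label{l:entropy}
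We have $\P\big(\sigma^{*\ell}(g_\ell)>e^{-(h-\eta)\ell}\big)\ll e^{-c\ell}$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts on the trivalent tree $\mathcal T$ dual to the Farey tessellation, with vertex stabilisers of order $6$. Fix a vertex $o$, and put $|g|=d(o,go)$ and $\beta=\lim\E|g_\ell|/\ell$. Our semigroup contains two hyperbolic matrices with no common fixed point, so the walk on $\mathcal T$ is non-elementary. For such a walk, Gou\"ezel \cite{Go} proved that $\P(|g_\ell|\le(\beta-\varepsilon)\ell)$ decays exponentially for every $\varepsilon>0$.

Choose $t\geq2$ with $\E|g_t|\le(\beta+\varepsilon)t$ and $\log t\le\varepsilon t$. Let $J=\lfloor\ell/t\rfloor$, and let $b_1,\ldots,b_J$ be the successive products of $t$ steps. By subadditivity $H(\sigma^{*t})\ge ht$. Gou\"ezel's theorem and Hoeffding's inequality show that, outside an event of exponentially small probability,
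\begin{equation}\label{eq:typ}
|b_1\cdots b_J|\ge(\beta-\varepsilon)\ell,\qquad
\sum_j|b_j|\le(\beta+2\varepsilon)\ell,\qquad
\prod_j\sigma^{*t}(b_j)\le e^{-(h-\varepsilon)\ell}.
\end{equation}

We count the tuples that satisfy \eqref{eq:typ} and have a given product $g$. Joining the successive vertices $b_1\cdots b_jo$ gives a path from $o$ to $go$ of length at most $|g|+3\varepsilon\ell$. At most $2\varepsilon\ell$ of its steps move away from $go$, and every other step is forced. Hence there are $\ll\exp(O(\varepsilon\log(1/\varepsilon))\ell)$ possible paths. Given the path, there are $O(t)^J$ choices for the lengths $|b_j|$, and then at most $6^J$ tuples.

Finally, $g_\ell$ determines $b_1\cdots b_J$ up to $O_t(1)$ choices. If $\varepsilon$ is small in terms of $\eta$, then for each $g$ the probability that $g_\ell=g$ and \eqref{eq:typ} holds is $\ll e^{-(h-\eta/2)\ell}$. Now sum over the at most $e^{(h-\eta)\ell}$ elements $g$ with $\sigma^{*\ell}(g)>e^{-(h-\eta)\ell}$.
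\end{proof}

\begin{lemma}\label{l:mix}
Uniformly in primitive $a',b'\in\Z^2$ and coprime integers $s$ and $q\ge1$,
\[
\E\,\e\Big(\frac sq\,a'\cdot g_\ell b'\Big)=\frac{\mu(q)}{J_2(q)}+O(qe^{-c\ell}).
\]
\end{lemma}

\begin{proof}
Let $V_q$ be the set of the $J_2(q)$ primitive vectors in $(\Z/q\Z)^2$. Let $\mathcal Pf=\sum_\gamma\sigma(\gamma)f\circ\gamma$ act on the functions of mean zero in $\ell^2(V_q)$. Suppose that $\|f\|_2=1$ and $|\langle\mathcal Pf,f\rangle|\ge1-\varepsilon$. Then there is $z$ of modulus $1$ with $\|f\circ\gamma-zf\|_2\ll\sqrt\varepsilon$ for every $\gamma$ in the support of $\sigma$.

The commutator subgroup $\Gamma'$ is a congruence subgroup of index $12$. Each member of a fixed finite generating set of $\Gamma'$ is a word of exponent sum zero in the support of $\sigma$, so it moves $f$ by $O(\sqrt\varepsilon)$. Since $\Gamma=\Gamma'\langle\mathsf L\rangle$, the group $\Gamma'$ is transitive on $V_q$. By Selberg's theorem the congruence quotients of $\Gamma'$ form a family of expanders \cite[Chapter 4]{Lu}. Thus $\varepsilon\gg1$, uniformly in $q$.

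So the numerical radius of $\mathcal P$ is at most $1-c$. Berger's power inequality \cite{Pe} gives $\|\mathcal P^\ell\|\le2(1-c)^\ell$. The function $v\mapsto\e(sa'\cdot v/q)$ has norm at most $q$, and its mean on $V_q$ is $\mu(q)/J_2(q)$ by M\"obius inversion. The lemma follows.
\end{proof}

\subsection{Cutting the word into blocks}
Let $D$ be an integer that is large in terms of $\eta$, with $D\le n/10$. Put
\[
t_0=0,\qquad t_{j+1}=t_j+\lceil\eta\max(t_j,D)\rceil,
\]
and let $J$ be maximal with $2t_{J+1}\le n$. Cut the word $\gamma_1\cdots\gamma_n$ at the positions $t_j$ and $n-t_j$ for $j\le J$. This writes $g_n=B_1\cdots B_N$ with independent blocks $B_j$, whose lengths we call $\ell_j$. A block at distance $d$ from the nearer end has length comparable to $\eta\max(d,D)$, with absolute constants. Adjacent lengths have ratio at most $5$.

For $g\in\SL_2(\R)$, the singular value decomposition supplies unit vectors $x(g),y(g)$ with
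\begin{equation}\label{eq:svd}
\big\|g-\|g\|\,x(g)y(g)^T\big\|=\|g\|^{-1}.
\end{equation}
Write $x_j=x(B_j)$ and $y_j=y(B_j)$. Let $\tilde x_j$ be the point nearest to $x_j$ in a fixed $e^{-\eta\ell_j}$-net of the unit circle with $O(e^{\eta\ell_j})$ points. Let $G$ be the event that all of the following hold:
\begin{gather}
\big|\log\|B_j\|-\lambda\ell_j\big|\le\eta\ell_j,\qquad
\sigma^{*\ell_j}(B_j)\le e^{-(h-\eta)\ell_j}\qquad(1\le j\le N),\label{eq:G1}\\
|y_{j-1}\cdot\tilde x_j|\ge2e^{-\eta\ell_j}\qquad(2\le j\le N),\label{eq:G2}\\
|a\cdot x_1|\ge e^{-\eta\ell_1}|a|,\qquad|y_N\cdot b|\ge e^{-\eta\ell_N}|b|.\label{eq:G3}
\end{gather}

For a unit vector $y$ we have $|B_j^Ty|\le\|B_j\||y\cdot x_j|+\|B_j\|^{-1}$. So Lemma~\ref{l:ld}, with $\eta/4$ in place of $\eta$, gives $\P(|y\cdot x_j|<3e^{-\eta\ell_j})\ll e^{-c\ell_j}$ uniformly in $y$. The same holds with $y_j$ in place of $x_j$. Together with Lemmas \ref{l:ld} and \ref{l:entropy}, this shows that each condition involving $B_j$ fails with probability $\ll e^{-c\ell_j}$. Therefore
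\begin{equation}\label{eq:PG}
\P(G)=1+O(e^{-cD}).
\end{equation}

A \emph{run} is a product $B=B_i\cdots B_j$ of consecutive blocks. We call it \emph{good} if it satisfies those conditions in \eqref{eq:G1}--\eqref{eq:G2} that involve only its own blocks. Directions are always taken up to sign.

\begin{lemma}\label{l:run}
Let $B=B_i\cdots B_j$ be a run of total length $\ell$, and fix $v\ne0$. Let $\mathcal E$ be the event that $B$ is good and $|y_j\cdot v|\ge e^{-6\eta\ell_j}|v|$.
\begin{enumerate}
\item On $\mathcal E$ we have $\|B\|=e^{(\lambda+O(\eta))\ell}$ and $|Bv|\asymp\|B\||y_j\cdot v|$. The direction of $Bv$ is within $O(e^{-(2\lambda-8\eta)\ell_i})$ of $x_i$.
\item For every $w$ we have $\P(\mathcal E,\ Bv=w)\le e^{-(h-O(\eta))\ell}$.
\item For every arc $I$ of directions,
\[
\P\big(B\text{ is good},\ x(B)\in I\big)\le(1+|I|e^{2\lambda\ell})\,e^{-(h-O(\eta))\ell}.
\]
\end{enumerate}
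The same statements hold for $B^T$, with $x$ and $y$ interchanged and the order of the blocks reversed.
\end{lemma}

\begin{proof}
(1) By \eqref{eq:svd},
\[
B_jv=\|B_j\|(y_j\cdot v)\big(x_j+O(e^{-(2\lambda-8\eta)\ell_j})\big).
\]
By \eqref{eq:G2}, $|y_{j-1}\cdot x_j|\ge e^{-\eta\ell_j}$. Hence $v'=B_jv$ satisfies
\[
|y_{j-1}\cdot v'|=\big(1+O(e^{-\lambda\ell_j})\big)|y_{j-1}\cdot x_j||v'|\ge e^{-6\eta\ell_{j-1}}|v'|,
\]
and we may iterate. The relative errors are summable, so
\[
|Bv|\asymp|y_j\cdot v|\prod_{i\le t\le j}\|B_t\|\prod_{i<t\le j}|y_{t-1}\cdot x_t|.
\]
Apply this to two orthogonal unit vectors at angle $\pi/4$ to $y_j$. It follows that the two products together are $\asymp\|B\|$. This proves (1).

(2) We first note that
\begin{equation}\label{eq:count}
\#\{g\in\Gamma:Y\le\|g\|\le Y',\ x(g)\in I\}\ll(Y'/Y)^3(1+|I|Y^2).
\end{equation}
Indeed, the longer column of $g$ is a primitive vector of length between $Y/2$ and $Y'$, and its direction is within $O(Y^{-2})$ of $I$. Distinct directions of such vectors are at least $Y'^{-2}$ apart. Given that column, there are $O(Y'/Y)$ choices for the other one.

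If $Bv=w$, then (1) and \eqref{eq:count} leave $e^{O(\eta)\ell_i}$ choices for $B_i$. Each has probability at most $e^{-(h-\eta)\ell_i}$. Replace $w$ by $B_i^{-1}w$ and continue.

(3) One of the two standard basis vectors $v$ satisfies $|y_j\cdot v|\ge1/2$. So (2) bounds the probability that $B$ is good and equal to a given matrix. Count the matrices by (1) and \eqref{eq:count}.

The proof for transposes is the same, since adjacent block lengths are comparable.
\end{proof}

In particular, part (1) and \eqref{eq:G3} give
\begin{equation}\label{eq:size}
|\nu_n|=e^{(\lambda+O(\eta))n}\qquad\text{on }G.
\end{equation}

\subsection{The minor arcs}
For a finitely supported $f:\Z^2\to\mathbb C$ put $\widehat f(\xi)=\sum_uf(u)\e(u\cdot\xi)$. Let $U\ge2$, and for $\beta\in\{0,1\}^2$ put $f_\beta(u)=(u/U)^\beta f(u)$. The Sobolev--Gallagher inequality, applied in each coordinate, gives
\begin{equation}\label{eq:sob}
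|\widehat f(\xi)|^2\ll U^2\sum_\beta\int_{|\zeta|_\infty\le1/U}|\widehat{f_\beta}(\xi+\zeta)|^2\,d\zeta .
\end{equation}
By Plancherel's theorem, every positive measure $\tau$ on $\R^2/\Z^2$ therefore satisfies
\begin{equation}\label{eq:ls}
\int|\widehat f|^2\,d\tau\ll U^2\sup_\xi\tau\big(\xi+[-1/U,1/U]^2\big)\sum_\beta\|f_\beta\|_2^2 .
\end{equation}

Let $Q$ be large with $Q\le e^{n/10}$, and take $D=\lfloor\log Q\rfloor$. Fix a smooth even $\psi\ge0$, supported on $\frac12\le|t|\le2$, such that $\sum_X\psi(t/X)=1$ for $|t|\ge1$. Here and below $X$ runs over $1,2,4,\ldots$. Define
\[
S_X(\alpha)=\E\big[\one_G\,\psi(\nu_n/X)\,\e(\alpha\nu_n)\big],\qquad
R_X(\alpha)=\min_{q\ge1}\max\big(q,X\|q\alpha\|\big),
\]
where $\|q\alpha\|$ is the distance to the nearest integer. Dirichlet's theorem gives $R_X(\alpha)\le\sqrt X$. By \eqref{eq:size}, $S_X$ vanishes unless $X=e^{(\lambda+O(\eta))n}$.

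\begin{lemma}\label{l:minor}
Assume \eqref{eq:hyp}. If $\eta$ is small enough in terms of $\sigma$, then
\[
\sum_X\bigg(X\int_{\substack{\alpha\in\R/\Z\\R_X(\alpha)>Q}}|S_X(\alpha)|^2\,d\alpha\bigg)^{1/2}\ll Q^{-c}.
\]
\end{lemma}

\begin{proof}
Put $\delta=\min(1,h/(2\lambda))$, so that $\delta>4/5$. Let $R\in\{Q,2Q,4Q,\ldots\}$, let $T\le2R$ be a power of $2$, and put $K=2R/T\ge1$. Let $\mathfrak n_X$ be the set of $\alpha$ for which $R<R_X(\alpha)\le2R$ and the minimum is attained at some $q\in[T,2T)$. Such an $\alpha$ is within $K/X$ of a fraction with denominator less than $2T$. Thus $\mathfrak n_X$ has measure $O(R^2/X)$, and it is empty unless $R<\sqrt X$.

Write $A\lesssim B$ for $A\ll R^{O(\eta)}B$, and $A\approx B$ for $A\lesssim B\lesssim A$. It suffices to prove that
\begin{equation}\label{eq:goal}
\sum_X\bigg(X\int_{\mathfrak n_X}|S_X|^2\bigg)^{1/2}\lesssim R^{(4-5\delta)/2},
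\end{equation}
because we can then sum over $T$ and $R$. Since $D\le\log R$, every block within distance $O(\log R)$ of an end has length $O(\eta\log R)$. We use this repeatedly.

\medskip\noindent\emph{Step 1: the first cut.}
Put $V=R^{1/2-\eta}$ and $U=X/V$. Let $B_i\cdots B_N$ be the longest final run whose length $\ell$ satisfies $|b|e^{(\lambda+\eta)\ell}\le V$. It is non-empty, it does not depend on $X$, and $\ell\le(1/4+O(\eta))n$. Write
\[
u=(B_1\cdots B_{i-1})^Ta,\qquad w=B_i\cdots B_Nb,\qquad\nu_n=u\cdot w .
\]
Let $G^-$ and $G^+$ comprise the conditions of $G$ that involve only blocks to the left, or only blocks to the right, of the cut. Exactly one condition remains, namely \eqref{eq:G2} with $j=i$.

By Lemma~\ref{l:run}, on $G^+$ the primitive vector $w$ satisfies $|w|\le V$ and $|w|\approx R^{1/2}$. The same lemma gives
\begin{equation}\label{eq:watom}
\max_{w_0}\P(G^+,\ w=w_0)\lesssim R^{-\delta}.
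\end{equation}
On $G$, the directions of $u$ and $w$ are close enough to $y_{i-1}$ and $x_i$ to give $|\nu_n|\approx|u||w|$. So the event $|u|\approx U$, with suitable fixed constants, holds whenever $\one_G\psi(\nu_n/X)\ne0$. Call this event $F_X$, and note that $\sum_X\P(F_X)\lesssim1$.

Put $\widetilde S_X(\alpha)=\E[\one_{G\cap F_X}\e(\alpha\nu_n)]$. With $\widehat\psi(t)=\int\psi(y)\e(-ty)\,dy$, we have
\[
S_X(\alpha)=\int_\R\widehat\psi(t)\,\widetilde S_X(\alpha+t/X)\,dt .
\]
As $|\widetilde S_X|\le\P(F_X)$, the range $|t|>R^\eta$ contributes $O(R^{-10})$ to \eqref{eq:goal}. By Minkowski's inequality it is now enough to prove \eqref{eq:goal} for $\widetilde S_X$, with $\mathfrak n_X$ replaced by its $R^\eta/X$-neighbourhood $\mathfrak n_X'$. From the definition of $R_X$,
\begin{equation}\label{eq:stillminor}
R_X(\alpha)\ge\tfrac12R^{1-\eta}\qquad(\alpha\in\mathfrak n'_X).
\end{equation}

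The remaining condition depends on the right-hand blocks only through $\tilde x_i$, which takes $\lesssim1$ values. Condition on those blocks, apply the Cauchy--Schwarz inequality and use \eqref{eq:watom}. We obtain
\begin{equation}\label{eq:pinned}
\int_{\mathfrak n'_X}|\widetilde S_X|^2\lesssim R^{-\delta}\sup_f\sum_{w_0}\int_{\mathfrak n'_X}|\widehat f(\alpha w_0)|^2\,d\alpha .
\end{equation}
Here $w_0$ runs over the primitive vectors with $|w_0|\le V$ and $|w_0|\approx V$. The supremum is over all $f$ with
\begin{equation}\label{eq:dom}
|f(v)|\le\P(G^-\cap F_X,\ u=v)\qquad(v\in\Z^2).
\end{equation}

\medskip\noindent\emph{Step 2: the points $\alpha w_0$ are well separated.}
Suppose that $\alpha,\alpha'\in\mathfrak n_X'$ and
\[
\alpha w_0-\alpha'w_0'=z+\zeta,\qquad z\in\Z^2,\quad|\zeta|_\infty\le2/U .
\]
Taking the determinant with $w_0'$ shows that $q=|\det(w_0,w_0')|$ satisfies $q\le V^2$ and $\|q\alpha\|\le3V^2/X$. Since $V^2=R^{1-2\eta}$, \eqref{eq:stillminor} forces $q=0$, so $w_0'=\pm w_0$.

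If $w_0'=w_0$, then $|\det(z,w_0)|\le3V^2/X<1$. Hence $z\in\Z w_0$, and $\|\alpha-\alpha'\|\ll1/(U|w_0|)\approx1/X$. Consequently, for every $\xi\in\R^2/\Z^2$,
\[
\sum_{w_0}\operatorname{meas}\big\{\alpha\in\mathfrak n'_X:\alpha w_0\in\xi+[-1/U,1/U]^2\big\}\lesssim1/X .
\]

Let $\mathcal Z$ be the set of points of $\mathbb Q^2/\Z^2$ of order less than $2T$. There is $\Delta\approx K/U$ such that all the squares $\alpha w_0+[-1/U,1/U]^2$ lie in $\mathcal X=\mathcal Z+[-\Delta,\Delta]^2$. Insert \eqref{eq:sob} into \eqref{eq:pinned}, noting that $|f_\beta|\lesssim|f|$. This gives
\begin{equation}\label{eq:torus}
X\int_{\mathfrak n'_X}|\widetilde S_X|^2\lesssim R^{-\delta}\sup_f\,U^2\int_{\mathcal X}|\widehat f(\xi)|^2\,d\xi ,
\end{equation}
with $f$ still subject to \eqref{eq:dom}.

\medskip\noindent\emph{Step 3: the case $T^2K^{3/2}R^{1/2}>e^{\lambda n}$.}
Here $e^{\lambda n}\ll R^{5/2}$, so $n\ll\log R$. Thus there are $\lesssim1$ relevant values of $X$. Each has $X\approx e^{\lambda n}$ and $U\lesssim R^2$. Lemma~\ref{l:run}(2) gives $\|f\|_\infty\lesssim U^{-2\delta}$, while $\|f\|_1\le1$. By Plancherel's theorem, \eqref{eq:torus} is
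\[
\lesssim R^{-\delta}U^{2-2\delta}\lesssim R^{4-5\delta}.
\]
This proves \eqref{eq:goal} in this case.

\medskip\noindent\emph{Step 4: the case $T^2K^{3/2}R^{1/2}\le e^{\lambda n}$.}
Put $U_0=T^2K$, and split the left-hand blocks into three runs,
\[
B_1\cdots B_{i-1}=PMZ.
\]
Take $P$ to be the longest initial run of length at most $(\log U_0)/\lambda$, and $Z$ the longest final run of length at most $(\log K)/(2\lambda)$. They are disjoint by the assumption of this step, and the cuts do not depend on $X$. An empty run is read as the identity.

Put $u_0=P^Ta$ and $A=MZ$, so that $u=A^Tu_0$. On $G^-\cap F_X$, Lemma~\ref{l:run}(1) gives
\[
|u_0|\approx U_0,\qquad\|Z\|\approx K^{1/2},\qquad|M^Tu_0|\approx\|M\||u_0|,\qquad U\approx|u|\approx\|Z\||M^Tu_0|.
\]
Although $M$ may be long, the loss in the third relation depends only on the length of its first block. It follows that
\begin{equation}\label{eq:Msize}
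\|A\|\approx U/U_0,\qquad\|M\|\approx U/(U_0K^{1/2}).
\end{equation}
Let $\pi_X$ be the probability of the second relation in \eqref{eq:Msize}. Then $\sum_X\pi_X\lesssim1$.

Choose a Schwartz function $\Phi\ge0$ on $\R^2$, with $\Phi\ge1$ on $[-1,1]^2$ and with compactly supported Fourier transform. Let $\tau$ be the sum over $z\in\mathcal Z$ of the images of the measure $\Phi(\zeta/\Delta)\,d\zeta$ under $\zeta\mapsto z+\zeta$. Then $\int_{\mathcal X}|\widehat f|^2\le\int|\widehat f|^2\,d\tau$. Moreover, the characters $\e(v\cdot\xi)$ and $\e(v'\cdot\xi)$ are orthogonal in $L^2(\tau)$ unless $|v-v'|\lesssim U/K$.

By \eqref{eq:dom} we may write
\[
\widehat f(\xi)=\E\big[\one_{G^-\cap F_X}\,\theta(u)\,\e(u\cdot\xi)\big]\qquad\text{with }|\theta|\le1.
\]
Divide the circle of directions into arcs $I$ of length $\asymp1/K$, and split $f=\sum_If_I$ according to the arc containing $y(Z)$. By \eqref{eq:svd}, the direction of $u$ is at distance $\lesssim1/K$ from $y(Z)$. As $|u|\approx U$, each $\widehat{f_I}$ is orthogonal in $L^2(\tau)$ to all but $\lesss im1$ of the others. (If $Z$ is empty then $K\approx1$ and we use one class.) Hence
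\begin{equation}\label{eq:orth}
\int|\widehat f|^2\,d\tau\lesssim\sum_I\int|\widehat{f_I}|^2\,d\tau .
\end{equation}

Let $p_I$ be the probability that $Z$ is good, $y(Z)\in I$, and the second relation in \eqref{eq:Msize} holds. The runs $M$ and $Z$ are independent, so Lemma~\ref{l:run}(3) gives
\begin{equation}\label{eq:pI}
p_I\lesssim\pi_XK^{-\delta},\qquad\sum_Ip_I\le\pi_X .
\end{equation}

Now condition on the blocks of $M$ and $Z$. We may assume \eqref{eq:Msize}, since otherwise there is no contribution. The conditional expectation has the form $\widehat\phi(A\xi)$, where $\phi$ is a function of $u_0$ supported on $|u_0|\approx U_0$. Lemma~\ref{l:run}(2) gives $\|\phi\|_2^2\lesssim U_0^{-2\delta}$. We claim that every square $\mathcal S$ of side $2/U_0$ satisfies
\begin{equation}\label{eq:push}
(A_*\tau)(\mathcal S)\lesssim K/U^2 .
\end{equation}

To see this, note that $A$ permutes $\mathcal Z$, and that the lifts of the points of $\mathcal Z$ to $\R^2$ are at least $(2T)^{-2}$ apart. For $j\ge0$, consider those $\zeta$ with $|\zeta|\le2^j\Delta$. They satisfy
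\[
|A\zeta|\lesssim2^jK/U_0=2^jT^{-2}.
\]
So there are $\lesssim4^j$ lifts $z$ for which $z+A\zeta$ can lie in $\mathcal S$. For each such $z$, the vector $\zeta$ is confined to a strip of width $\ll1/(U_0\|A\|)\approx1/U$, and therefore to a set of area $\lesssim2^jK/U^2$. Since $\Phi(\zeta/\Delta)\ll2^{-4j}$ on the $j$th dyadic shell, summing over $j$ proves \eqref{eq:push}.

Apply \eqref{eq:ls} to $\phi$ and $A_*\tau$ at the scale $U_0$. We get
\[
U^2\int|\widehat\phi(A\xi)|^2\,d\tau(\xi)\lesssim KU_0^{2-2\delta}.
\]
Remove the conditioning by Minkowski's inequality, and use \eqref{eq:orth} and \eqref{eq:pI}. This yields
\[
U^2\int|\widehat f|^2\,d\tau\lesssim KU_0^{2-2\delta}\sum_Ip_I^2\lesssim\pi_X^2K^{1-\delta}U_0^{2-2\delta}.
\]
Since $TK=2R$, $K\geq1$ and $\delta\le1$, the right side of \eqref{eq:torus} is
\[
\lesssim\pi_X^2\,T^{4-5\delta}K^{3-4\delta}\ll\pi_X^2R^{4-5\delta}.
\]
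Taking square roots and summing over $X$ proves \eqref{eq:goal}.
\end{proof}

\subsection{The major arcs and the proof of Theorem \ref{t:main}}
Fix $\eta$ as in Lemma~\ref{l:minor}. Write $E=E(n,Q)$, and for $q\le Q$ put
\[
\kappa(s,q)=\sum_{r\bmod q}\rho(r,q)\e(-sr/q).
\]
The definition of $E$ gives
\begin{equation}\label{eq:kappa}
|\kappa(s,q)|\le\|k\|+QE .
\end{equation}
The theorem is therefore trivial for bounded $Q$. Suppose that $Q$ is large and that $Q\le e^{c_1n}$, where $c_1>0$ is sufficiently small. By \eqref{eq:PG}, the complement of $G$ contributes $O(\|k\|Q^{-c})$.

Let $\chi$ be smooth, even, equal to $1$ on the support of $\psi$, and supported on $\frac14\le|t|\le4$. Put
\[
k_X(\alpha)=\sum_mk(m)\chi(m/X)\e(-\alpha m).
\]
Orthogonality gives
\[
\E[\one_Gk(\nu_n)]=\sum_X\int_0^1S_X(\alpha)k_X(\alpha)\,d\alpha .
\]
For the relevant $X$ we have $[X/4,4X]\subset[e^{\lambda n/2},e^{2\lambda n}]$. Also, the arcs $|\alpha-s/q|\le Q/X$, with $q\le Q$ and $(s,q)=1$, are disjoint. Outside them $R_X(\alpha)>Q$. Since $\int|k_X|^2\ll\|k\|^2X$, the Cauchy--Schwarz inequality and Lemma~\ref{l:minor} bound the total contribution from outside these arcs by $O(\|k\|Q^{-c})$.

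On the arcs, partial summation in each residue class gives
\[
k_X(s/q+\theta)=\kappa(s,q)X\widehat\chi(X\theta)+O(Q^2XE).
\]
The arcs have total measure $O(Q^3/X)$, and $\sum_X\|S_X\|_\infty\le1$. So the error term contributes $O(Q^5E)$. By \eqref{eq:kappa} and the rapid decay of $\widehat\chi$, we may extend each integral over $\theta$ to $\R$ at a total cost of $O(\|k\|/Q+E)$. Fourier inversion gives
\[
\int_\R S_X(s/q+\theta)X\widehat\chi(X\theta)\,d\theta=S_X(s/q).
\]
After summing over $X$, we are left with
\begin{equation}\label{eq:mainterm}
\sum_{q\le Q}\ \sum_{\substack{s\bmod q\\(s,q)=1}}\kappa(s,q)\,\E\big[\one_G\,\e(s\nu_n/q)\big].
\end{equation}

Let $G'$ be obtained from $G$ by dropping the conditions that involve the central block. That block has length $\gg n$, so $\P(G'\setminus G)\ll e^{-cn}$. Condition on all the other blocks and apply Lemma~\ref{l:mix} to the central one. We obtain
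\[
\E\big[\one_G\,\e(s\nu_n/q)\big]=\P(G')\frac{\mu(q)}{J_2(q)}+O(Qe^{-cn}).
\]
If $c_1$ is small, the error here contributes $O(\|k\|/Q+E)$ to \eqref{eq:mainterm}. Next, $\P(G')=1+O(Q^{-c})$ and $\sum_{q\le Q}\varphi(q)/J_2(q)\ll\log Q$. So \eqref{eq:kappa} lets us replace $\P(G')$ by $1$ with an acceptable error. Finally,
\[
\sum_{(s,q)=1}\kappa(s,q)=\sum_{r\bmod q}\rho(r,q)c_q(r).
\]
This proves Theorem~\ref{t:main}. \qed

\subsection{Proof of Theorem \ref{t:bounded}}
For fixed $Q$ we have $E(n,Q)\to0$. The identity $c_q(r)=\sum_{d\mid(q,r)}d\mu(q/d)$ gives
\[
\sum_{r\bmod q}\rho(r,q)c_q(r)=\sum_{d\mid q}d\mu(q/d)\rho(0,d).
\]
Since $\rho(0,d)\ll1/d$, the resulting double series converges absolutely. Let $n\to\infty$ and then $Q\to\infty$ in Theorem~\ref{t:main}. The limit is
\[
\sum_{d=1}^\infty\frac{\mu(d)\,d\,\rho(0,d)}{J_2(d)}\prod_{p\nmid d}\Big(1+\frac1{p^2-1}\Big)
=\zeta(2)\sum_{d=1}^\infty\frac{\mu(d)}d\rho(0,d),
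\]
as required. \qed

\section{Applications}

\subsection{The proof of Theorem \ref{t:primes}}\label{s:primes}
Let $k(m)=\log|m|$ if $|m|$ is prime, and $k(m)=0$ otherwise. Take $\rho(r,q)=\one_{(r,q)=1}/\varphi(q)$. Then $\|k\|\ll n$ and $\sum_r\rho(r,q)c_q(r)=\mu(q)$.

For fixed $B$, the Siegel--Walfisz theorem shows that $E(n,n^B)$ decays faster than any power of $n$. Theorem~\ref{t:main}, with $Q=n^B$ and $B$ large, gives
\begin{equation}\label{eq:theta}
\E\,k(\nu_n)=\sum_{q=1}^\infty\frac{\mu(q)^2}{J_2(q)}+O_A(n^{-A})=\zeta(2)+O_A(n^{-A}).
\end{equation}

Now use \eqref{eq:PG} and \eqref{eq:size} with $D=\lfloor n/10\rfloor$ and arbitrarily small $\eta$. For each $\varepsilon>0$ they show that $\big|\log|\nu_n|-\lambda n\big|\le\varepsilon n$ outside an event of exponentially small probability. Hence \eqref{eq:theta} implies the first assertion.

For the second, take $k(m)=\mu(|m|)$ and $\rho=0$, and use the Siegel--Walfisz theorem for $\mu$. \qed

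\subsection{The proof of Theorem \ref{t:standard}}\label{s:standard}
Both supports generate $\Gamma$. The group $\Gamma/\{\pm1\}$ acts simply transitively on the directed edges of $\mathcal T$. Let $e_0$ be the edge that crosses the geodesic $(0,\infty)$ into the triangle $(0,1,\infty)$. The two edges that continue $ge_0$ without backtracking are $g\mathsf Le_0$ and $g\mathsf Re_0$. The two that precede it are $g\mathsf L^{-1}e_0$ and $g\mathsf R^{-1}e_0$.

For either measure, the transition probabilities of the chain $g_ne_0$ are thus invariant under every automorphism of $\mathcal T$. The law of $g_ne_0$ is therefore invariant under the stabiliser of $e_0$ in the full automorphism group.

Let $\mathsf S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, which reverses $e_0$. An orbit of this stabiliser consists of the edges $\mathsf S^iW\mathsf S^je_0$, where $i,j\in\{0,1\}$ are fixed and $W$ runs over the $2^t$ words of a fixed length $t$ in $\mathsf L,\mathsf R$. Let $t_n$ be this length for the orbit of $g_ne_0$. Conditionally on the orbit, $W$ is uniform, and so
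\[
H(\sigma^{*n})\ge(\log2)\,\E t_n .
\]

The matrix $(\mathsf L+\mathsf R)/2$ has eigenvalue $3/2$ on the vector $(1,1)$. So the sum of the entries of $W$ has mean $2(3/2)^t$. Since $\mathsf S$ is orthogonal, Jensen's inequality gives
\[
\E\log\|g_n\|\le\log(3/2)\,\E t_n+\log2 .
\]
Hence $h/\lambda\ge\log2/\log(3/2)>1.7$. \qed

\subsection{The proof of Theorem \ref{t:stern}}\label{s:stern}
The row vectors $v_m=(s(m),s(m+1))$ satisfy $v_{2m}=v_m\mathsf L$ and $v_{2m+1}=v_m\mathsf R$, so they are primitive. If $m$ is uniform on $[2^nj,2^n(j+1))$, then $s(m)$ has the law of $\nu_n$ with $a=v_j$, $b=(1,0)$ and $\sigma$ uniform on $\{\mathsf L,\mathsf R\}$. By Theorems \ref{t:primes} and \ref{t:standard}, for each fixed $j\ge1$ this interval contains
\[
(1+o(1))\frac{\pi^2\,2^n}{6\lambda_0n}
\]
integers $m$ with $s(m)$ prime. Summing the case $j=1$ over smaller $n$ shows that $[1,2^n)$ contains $O(2^n/n)$ such integers.

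Fix $J\ge1$ and choose $n$ with $J\le x/2^n<2J$, so that $n\sim\log x/\log2$. Sum over the complete intervals below $x$, and bound the last interval by its full count. The number of $m\le x$ with $s(m)$ prime is then
\[
\big(1+O(1/J)+o(1)\big)\frac{\pi^2\log2}{6\lambda_0}\,\frac x{\log x}.
\]
Let $J\to\infty$. \qed

\subsection{The proof of Theorem \ref{t:rest}}\label{s:rest}
Apply Theorem~\ref{t:bounded} to the even extension of the relevant indicator function. In part (1) all the densities vanish.

In part (2), the density of squarefree integers in the class $r\bmod q$ exists and depends only on $q$ and $(r,q)$. It is therefore the same on both half-lines. For squarefree $d$ we have $\rho(0,d)=\zeta(2)^{-1}\prod_{p\mid d}(p+1)^{-1}$, which gives the stated product.

In part (3), let $\varrho$ denote Dickman's function. It is classical that the integers $m$ with no prime factor above $m^{1/u}$ have density $\varrho(u)/q$ in every fixed class modulo $q$; see \cite{HT}. The limit is $\varrho(u)\zeta(2)\sum_d\mu(d)d^{-2}=\varrho(u)$. \qed

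\end{document}
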